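\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\CC}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\Smin}{\mathcal S}
\newcommand{\U}{\mathcal U}
\newcommand{\Y}{\mathcal Y}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathbf A}
\newcommand{\g}{\mathfrak g}
\newcommand{\J}{\mathsf J}
\newcommand{\q}{\mathsf q}
\newcommand{\x}{\mathbf x}
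\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Sec}{{\rm Sec}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\ch}{{\rm ch}}

\title{Factorization of chiral homology and derived projective covers for the triplet $W$-algebra $\W_{p_+,p_-}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the chiral homology of any $C_2$-cofinite vertex operator algebra of CFT type is finite dimensional in every degree and genus, and satisfies a factorization theorem. Neither simplicity nor rigidity is assumed. The factorization is governed by a dg algebra whose zeroth homology gives the usual module category. For the triplet algebra $\W_{p_+,p_-}$ we determine which projective covers stay projective over this dg algebra. Those of the simple modules $\X^\pm_{r,s}$ do, and they kill all higher chiral homology on every curve. Those of the minimal modules do not. Hence the chiral homology of $\W_{p_+,p_-}$ is not the derived functor of conformal blocks.
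\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The triplet $W$-algebra $\W=\W_{p_+,p_-}$ was defined by Feigin, Gainutdinov, Semikhatov and Tipunin \cite{FGST} for coprime integers $p_->p_+\geq2$. It is $C_2$-cofinite, and its simple modules are the modules $\X^\pm_{r,s}$ together with the Virasoro minimal modules $L(h_{r,s})$ \cite{AM,TW}. Nakano \cite{Na1} determined the projective covers of all of them. The projective covers of the $\X^\pm_{r,s}$ are rigid \cite{Na2}, whereas the projective covers $\PP(h_{r,s})$ of the minimal modules have no duals \cite{GRW}. This is possible because $\W$ is not simple, so the rigidity theorem of \cite{Mc2} does not apply to it.

Projective modules matter in conformal field theory because they are what is summed over when a surface is cut open. For conformal blocks this is the sewing-factorization theorem, proved for all $C_2$-cofinite vertex operator algebras by Gui and Zhang \cite{GZ}. Conformal blocks are dual to the degree zero part of the chiral homology $H^\ch_*$ of Beilinson and Drinfeld \cite{BD}. Three questions arise. Are the higher groups finite dimensional? Do they factorize? Can they be computed from projective resolutions?

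Chiral homology was computed for enveloping and lattice algebras in \cite{BD}, and for integrable affine algebras by Rozenblyum \cite{Ro}. For general vertex algebras, van Ekeren and Heluani \cite{EH1,EH2} proved that $H^\ch_1$ of an elliptic curve is finite dimensional under two hypotheses, one of which does not visibly follow from $C_2$-cofiniteness. They asked what happens in higher degree and higher genus. Zuevsky \cite{Zu} treats $H^\ch_1$ in higher genus under analogous hypotheses. Nafcha \cite{Naf} proved a gluing formula for nodal curves in terms of a derived Zhu algebra.

In this paper we answer the first two questions for every $C_2$-cofinite vertex operator algebra $V$ of CFT type. By Theorems~\ref{thm:finite} and~\ref{thm:fact}:
\begin{itemize}
\item[(A)] The groups $H^\ch_i(X,V;M_1,\dots,M_k)$ are finite dimensional and form projectively flat bundles on the moduli of smooth curves. There is a dg algebra $\U$ such that the finite length $H_0\U$-modules are the $V$-modules, and cutting $X$ along a circle amounts to inserting the bimodule $\U$. In particular, the chiral homology of an elliptic curve is the Hochschild homology of $\U$.
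\end{itemize}
Every projective $V$-module $P$ lifts to a projective dg $\U$-module $\wt P$, which we call its derived projective cover. The third question asks whether $\wt P$ is quasi-isomorphic to $P$. Theorems~\ref{thm:acyclic} and~\ref{thm:minimal} settle this for every projective $\W$-module:
\begin{itemize}
\item[(B)] If $P$ is the projective cover of $\X^\pm_{r,s}$, then $\wt P\simeq P$. Moreover $H^\ch_i(X,\W;P,M_2,\dots,M_k)=0$ for all $i>0$, all connected curves $X$ and all modules $M_2,\dots,M_k$.
\item[(C)] The derived projective cover of $\PP(h_{r,s})$ has non-zero higher homology, which consists of minimal modules. More precisely,
\[
\dim H^\ch_2\bigl(\mathbb P^1,\W;\PP(h_{r,s}),L(h_{r,s})\bigr)\geq3,
\]
although the corresponding $\Ext^2$-group vanishes.
\end{itemize}
Thus the dg algebra in (A) cannot be replaced by the abelian category, and for $\W$ the difference is carried exactly by the minimal modules. We do not compute their multiplicities in $H_*\U$ beyond this bound.

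The main difficulty in (A) is that $C_2$-cofiniteness is a condition on generators, while higher chiral homology involves all higher syzygies. We overcome it by lifting one polynomial identity for $L_0$ to a simplicial homotopy. For (B) we compare two ways of cutting a torus; genus one is used in a related way in \cite{Mc1} to prove non-degeneracy of the braiding. The classes in (C) come from the $\mathfrak{sl}_2$-symmetry of $\W$ \cite{MS,Na3}. They obstruct a logarithmic deformation in the sense of Fjelstad et al.\ \cite{FJ}.

The sections are arranged as follows. In Section~\ref{sec:res} we resolve $V$ by enveloping algebras and express chiral homology through ordinary coinvariants. In Section~\ref{sec:fin} we prove finiteness and define $\U$. In Section~\ref{sec:fact} we prove factorization. Section~\ref{sec:acyc} treats the projective covers of the $\X^\pm_{r,s}$, and Section~\ref{sec:min} those of the minimal modules.

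\section{Enveloping algebras and coinvariants}\label{sec:res}

All vertex operator algebras are of CFT type, that is, $R=\bigoplus_{\Delta\geq0}R[\Delta]$ with $R[0]=\C|0\rangle$. The conformal vector is denoted by $T$. For $v\in R[\Delta]$ we put $v_n=v_{(n+\Delta-1)}$. We pass freely between simplicial objects and their normalized chain complexes, and write $H_i$ for the homology of either.

\subsection{The algebra of modes}

An $\N$-graded $R$-module is a weak module $M=\bigoplus_{j\geq0}M(j)$ with $v_nM(j)\subset M(j-n)$. No condition is imposed on $L_0$. Let $\A1_j$ be the $\N$-graded module freely generated by a vector $1_j$ of degree $j$, and let $\A_{ij}$ be its part of degree $i$. Then $\A=\A(R)=\bigoplus_{i,j}\A_{ij}$ is an algebra with idempotents $1_j$, and its modules are the $\N$-graded $R$-modules (cf.\ \cite{MNT,Hu2,DGK}). The corner $A=\A_{00}$ is the Zhu algebra. We put $\M=\A1_0$.

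Taking contragredients defines an anti-involution $t$ of $\A$, by which we identify left and right modules. Thus $\A$ is a module over $\A\otimes\A$, and we call the two actions its \emph{legs}. The operator $\Theta=\sum_j(L_0-j)1_j$ is central. Let $\q$ be the bimodule endomorphism of $\A$ with $\q(1_j)=1_{j-1}$, where $1_{-1}=0$.

\subsection{Enveloping algebras}

Let $U(V)$ be the enveloping vertex algebra of the Lie conformal algebra $V$, with the two vacuum vectors identified. It is of CFT type with conformal vector $T\in V\subset U(V)$. We call such an algebra an \emph{envelope}. It is freely generated by a graded complement $G$ of $L_{-1}V$ in $\bigoplus_{\Delta>0}V[\Delta]$. Its weak modules are the smooth modules of level one over the Lie algebra $\g$ of modes of $V$. Let $\g_{>0}$ be spanned by the $v_n$ with $n>0$.

We use two filtrations, both natural in $R$. The first is Li's decreasing filtration $F^pR$ \cite{Li}, for which $F^1R=C_2R$ and $v_{(n)}F^p\subset F^{p-n-1}$. The second is the increasing filtration of $\M$ by the total weight of the vectors whose modes are applied to $1_0$. For a commutative algebra $\RR$, let $\J\RR=\bigoplus_p\J_p\RR$ be its arc algebra, graded by the number of derivatives.

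\begin{lem}\label{lem:pbw}
Let $R=U(V)$ and $\RR=R/C_2R$.
\begin{enumerate}
\item $\RR={\rm Sym}(G)$, and naturally $F^pR/F^{p+1}R\simeq\J_p\RR\simeq\gr\,\A_{p0}$.
\item $\M={\rm Ind}_{\g_{>0}}^{\g}\C$ is free over $A$. The map $\q$ is surjective with kernel $\M\otimes_A\M^t$. Hence $\A1_j$ has a finite filtration with quotients $\M\otimes_A\A_{0m}$, $0\leq m\leq j$.
\item As a $\g$-bimodule over $\C[\q]/(\q^N)$, $\ker\q^N$ is generated by $e=1_{N-1}$ with the defining relations
\begin{equation}\label{eq:node}
v_ne=\q^nev_n,\qquad ev_{-n}=\q^nv_{-n}e\qquad(v\in V,\ n\geq0).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
By the Poincar\'e--Birkhoff--Witt theorem, $\A$ has the basis $u_-u_01_mu_+$ with $m\geq0$. Here $u_-,u_0,u_+$ are ordered monomials in the modes of a basis of $G$ with negative, zero and positive index. The map $\q$ lowers $m$ by one. This gives (2). The module presented in (3) has the basis $\q^su_-u_0eu_+$ with $0\leq s<N$, which gives (3). Finally, the commutator of two modes of generators raises the number of derivatives and lowers the total weight. So both associated graded spaces in (1) are polynomial in the derivatives of $G$.
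\end{proof}

The functor $U$ is a comonad. It gives a simplicial vertex operator algebra $R_\bullet$, with $R_j=U^{j+1}(V)$, all of whose maps preserve $T$. The inclusions $R_j\subset U(R_j)$ contract the augmentation $R_\bullet\to V$, so this is a resolution.

\subsection{Coinvariants}

By a \emph{family} we mean a generically smooth projective family $X\to B$ of nodal curves, with disjoint smooth sections $x_1,\dots,x_k$ and local coordinates along them. The ring $\OO(B)$ is an affine domain or the ring of holomorphic functions on a compact polydisc, so it is Noetherian. Put $\x=\sum x_i$ and $\omega_{\log}=\omega_{X/B}(\x)$. We require that each irreducible component of each fibre meets $\x$, and that $\omega_{\log}$ has non-negative degree on it. Then $X\setminus\x$ is affine, and on each fibre
\begin{equation}\label{eq:van}
H^0(\omega_{\log}^{1-\Delta}(-\x))=0,\qquad H^1(\omega_{\log}^{1-\Delta}(-\x))=H^0(\omega_{\log}^{\Delta})^*\qquad(\Delta\geq1).
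\end{equation}

Let $\g_X$ be the chiral Lie algebra of $V$ on $X\setminus\x$ \cite{FB,DGT}, modulo the sections coming from the vacuum, which act by zero. It is filtered by weight, with quotients $G[\Delta]\otimes\Gamma(X\setminus\x,\omega_{X/B}^{1-\Delta})$. At a node $xy=q$, its local sections are topologically spanned by elements which act as $q^bv_{a-b}$ on one branch and as the transpose of $-q^av_{a-b}$ on the other, where $a,b\geq0$. For a module $M$ over $\A(R)^{\otimes k}$, let $[M]_X$ be the coinvariants of $M\otimes\OO(B)$ under the chiral Lie algebra of $R$. They are functorial in the pair $(R,M)$.

We write $H^\ch_*(X,V;M)$ for the chiral homology of a smooth curve with $M$ inserted at $\x$ \cite[Section 4.2]{BD}. Inserting $V$ at a further point does not change it.

\begin{thm}[{\cite[Section 4.8]{BD}}]\label{thm:BD}
For a smooth curve $X$, $H^\ch_*(X,U(V);M)$ is the Lie algebra homology $H_*(\g_X,M)$. In degree zero it is $[M]_X$.
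\end{thm}

For a graded commutative algebra $\RR$ with $\RR[0]=\C$, let $\Sec_X(\RR)$ be the $\OO(B)$-algebra representing graded homomorphisms $\RR\to\bigoplus_\Delta H^0(X,\omega^\Delta_{\log})$.

\begin{lem}\label{lem:acyc}
Let $R=U(V)$ and let $X$ be a family.
\begin{enumerate}
\item $[M]_X=H_0(\g_X,M)$ for every $\A^{\otimes k}$-module $M$.
\item If $M$ is projective, then $[M]_X$ is projective over $\OO(B)$ and $H_i(\g_X,M)=0$ for $i>0$. Hence $H_*(\g_X,-)$ is the left derived functor of $[-]_X$.
\item There is an isomorphism $\Sec_X(R/C_2R)\simeq\gr[\M^{\otimes k}]_X$, natural in $R$.
\end{enumerate}
\end{lem}

\begin{proof}
Filter the Chevalley--Eilenberg complex of $\M^{\otimes k}$ by weight. The associated graded complex is the Koszul complex of the map $\gr\,\g_X\to\bigoplus_{i=1}^k\gr(\g/\g_{>0})\otimes\OO(B)$. By \eqref{eq:van} this map is injective, with projective cokernel $Q=\bigoplus_\Delta G[\Delta]\otimes H^0(\omega_{\log}^\Delta)^*$. So the higher homology vanishes and $\gr H_0={\rm Sym}(Q)$.

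By Lemma~\ref{lem:pbw}(2), for every projective $M$ the higher homology vanishes and $H_0(\g_X,M)$ is projective. The surjection $H_0(\g_X,M)\to[M]_X$ is bijective on smooth fibres by Theorem~\ref{thm:BD}, and is therefore bijective. Right exactness extends this to all $M$.

For any $R$, the space $\gr\,\M$ is naturally a quotient of $\J(R/C_2R)$. By the residue theorem, the symbols of the chiral Lie algebra cut out those $k$-tuples of arcs which extend to global sections. So $\Sec_X(R/C_2R)$ maps naturally onto $\gr[\M^{\otimes k}]_X$. For an envelope both sides are ${\rm Sym}(Q)$.
\end{proof}

From now on $V$ is fixed, and $\A$, $A$, $\M$ denote the simplicial objects attached to $R_\bullet$. For a simplicial $\A^{\otimes k}$-module $M$ we put
\[
C(X;M)=[\A^{\otimes k}]_X\otimes^{\rm L}_{\A^{\otimes k}}M.
\]
It is computed by $[M_\bullet]_X$ for any resolution $M_\bullet\to M$ whose terms have no higher Lie algebra homology.

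\begin{prop}\label{prop:ch}
For a smooth curve $X$ and $\N$-graded $V$-modules $M_1,\dots,M_k$, the homology of $C(X;M_1\otimes\dots\otimes M_k)$ is $H^\ch_*(X,V;M_1,\dots,M_k)$.
\end{prop}

\begin{proof}
Choose a resolution $M_\bullet$ with projective terms. The chiral chain complex is obtained by applying exact functors to the tensor powers of the algebra and to the module. So it takes $(R_\bullet,M_\bullet)\to(V,M)$ to a quasi-isomorphism. By Theorem~\ref{thm:BD} and Lemma~\ref{lem:acyc}, the chiral chain complex of $(R_j,M_j)$ maps quasi-isomorphically onto $[M_j]_X$.
\end{proof}

\section{Finiteness}\label{sec:fin}

In the rest of the paper $V$ is $C_2$-cofinite. Let $\CC$ be its category of grading-restricted generalized modules. All objects of $\CC$ have finite length, and $\CC$ is a braided tensor category with enough projectives \cite{Hu1,HLZ}. We write $M^*$ for the contragredient of $M$.

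\subsection{The derived $C_2$-algebra}

Put $\RR=R_\bullet/C_2R_\bullet$. It is a simplicial graded commutative algebra with polynomial terms, and $H_0\RR=V/C_2V$.

\begin{lem}\label{lem:comm}
Suppose that $H_j\RR$ is finite dimensional for $j\leq d$. Then, for $j\leq d$, the spaces $H_j(\J_p\RR)$ are finite dimensional and $H_j\Sec_X(\RR)$ is finitely generated over $\OO(B)$.
\end{lem}

\begin{proof}
The functors $\J_p$ and $\Sec_X$ preserve weak equivalences between simplicial algebras with polynomial terms \cite{Qu}. By the step-by-step construction \cite{An}, we may therefore assume that $\RR_j$ is finitely generated for $j\leq d$. By the Noetherian property, $H_j(\J_p\RR)$ is then finitely generated over $H_0\RR$, and $H_j\Sec_X(\RR)$ is finitely generated over $\Sec_X(H_0\RR)$.

The fibres of $X$ are reduced, and the elements of positive weight in $H_0\RR$ are nilpotent. So each fibre of ${\rm Spec}\,\Sec_X(H_0\RR)\to B$ is supported at the origin. Being graded and finitely generated, this algebra is finite over $\OO(B)$.
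\end{proof}

\begin{thm}\label{thm:C2}
The space $H_i\RR$ is finite dimensional for every $i$.
\end{thm}

\begin{proof}
For any $R$, let $N(R)$ be the weak module freely generated by a vector $w$ with $v_nw=0$ for $v\in R[\Delta]$ and $n>\Delta$. Each homogeneous functional on $R/C_2R$ satisfies these relations in the contragredient of $R$. So each element $h=uw$ of $N(R)$, with $u$ a polynomial in the modes, gives a well-defined map
\[
\hat h={\rm pr}\circ u^t:R\to R/C_2R.
\]

We have $H_0N(R_\bullet)=N(V)$. Since $V$ is $C_2$-cofinite, $L_0$ is locally finite on every weak $V$-module \cite{ABD,Mi}. So there are a polynomial $f\neq0$ and an element $h\in N(R_1)$ with $d_0h=f(L_0)w$ and $d_1h=0$. The $1$-simplex $h$ gives a simplicial homotopy between ${\rm pr}\circ f(L_0)$ and the zero map $R_\bullet\to\RR$.

Now $h$ involves finitely many words in the modes, and the simplicial operators do not change the indices in these words. Since $v_{(n)}F^p\subset F^{p-n-1}$, the homotopy vanishes on $F^pR_\bullet$ for some $p$. Therefore
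\[
{\rm pr}\circ f(L_0):R_\bullet/F^pR_\bullet\longrightarrow\RR
\]
is null-homotopic. In every weight $\Delta$ with $f(\Delta)\neq0$, the long exact sequence then gives an injection
\[
H_i(\RR)[\Delta]\hookrightarrow H_{i-1}(F^1R_\bullet/F^pR_\bullet)[\Delta].
\]

We argue by induction on $i$. By Lemmas~\ref{lem:pbw}(1) and~\ref{lem:comm}, the space $H_{i-1}(F^1/F^p)$ is finite dimensional. So $H_i\RR$ lives in finitely many weights, and each weight space is finite dimensional.
\end{proof}

\subsection{The dg algebra $\U$}

\begin{lem}\label{lem:fin}
The spaces $H_i\A_{jm}$ are finite dimensional, and $H_i[\A1_{j_1}\otimes\dots\otimes\A1_{j_k}]_X$ is finitely generated over $\OO(B)$.
\end{lem}

\begin{proof}
For $\A_{p0}$ and $[\M^{\otimes k}]_X$, pass to the associated graded objects and apply Lemmas~\ref{lem:pbw}(1), \ref{lem:acyc}(3), \ref{lem:comm} and Theorem~\ref{thm:C2}. The anti-involution gives the claim for $\A_{0p}$. In general we use the finite filtrations of Lemma~\ref{lem:pbw}(2), on which coinvariants are exact by Lemma~\ref{lem:acyc}. The quotients are tensor products, over $A$ or $A^{\otimes k}$, of objects already treated, with one factor termwise free. The K\"unneth spectral sequence completes the proof.
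\end{proof}

Let $\Sp$ be the finite set of eigenvalues of $L_0$ on the Zhu algebra $H_0A$. Let $\Lambda\subset\Sp$ consist of the element of least real part in each class modulo $\Z$. We grade $M\in\CC$ by letting $M(j)$ be the sum of the generalized eigenspaces $M[\lambda+j]$, $\lambda\in\Lambda$.

\begin{dfn}
Let $\U$ be the localization of $\A$ at the polynomials in $\Theta$ having no zero in $\Lambda$. Let $\D_k$ be the full subcategory of the derived category of $\U^{\otimes k}$ whose objects $M$ have $H_iM=0$ for $i<0$ and $H_iM$ of finite length for all $i$.
\end{dfn}

On the homology groups in Lemma~\ref{lem:fin}, $\Theta$ acts through a finite dimensional algebra, so localization picks out a direct summand. The finite length $H_0\U$-modules are the objects of $\CC$. Each $H_i\U$ is a grading-restricted $V\otimes V$-module, so $\U\in\D_2$.

Every projective $P\in\CC$ is a summand of a finite sum of modules $H_0\U1_j$. Lifting the idempotent gives an object $\wt P\in\D_1$ with $\Hom(\wt P,Y)=\Hom(P,H_0Y)$ for all $Y\in\D_1$. We call $\wt P$ the \emph{derived projective cover} of $P$.

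\begin{thm}\label{thm:finite}
For every family $X$ and every $M\in\D_k$, the $\OO(B)$-modules $H_iC(X;M)$ are finitely generated. In particular, all chiral homology groups with coefficients in $\CC$ are finite dimensional.
\end{thm}

\begin{proof}
The object $M$ has a resolution with finitely many cells $\U1_{j_1}\otimes\dots\otimes\U1_{j_k}$ in each degree. Apply Lemma~\ref{lem:fin} and Proposition~\ref{prop:ch}.
\end{proof}

\begin{lem}\label{lem:two}
\begin{enumerate}
\item Inserting $V$ at a further point does not change $C(X;M)$.
\item For the sphere with coordinates $z$ and $1/z$ at $0$ and $\infty$, we have $[\U\otimes\U]_{\mathbb P^1}\simeq\U$. Hence $C(\mathbb P^1;O\otimes M)\simeq O^t\otimes^{\rm L}_\U M$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The vacuum module of an envelope is induced from the modes regular at the new point. Apply Shapiro's lemma in each simplicial degree.

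(2) We have $[\A\otimes\A]_{\mathbb P^1}=\A\otimes_\g\A$. This space is graded by the difference $s$ of the two inner degrees, and the part $s=0$ is $\A$. On the part of degree $s$, the two operators $\Theta$ differ by $s$. No two elements of $\Lambda$ differ by a non-zero integer, so for $s\neq0$ the homology vanishes after localization.
\end{proof}

\section{Factorization}\label{sec:fact}

\subsection{Sewing}

Let $\wt X\to B_0$ be a family with marked points $x_1,\dots,x_k$ and $r$ further pairs $y_a^\pm$, such that each component of each fibre contains some $x_i$. Plumbing by the equations $xy=q_a$ gives a family $X$ over $B=B_0\times\{|q_a|\leq\epsilon\}$. We use multi-index notation and put
\[
\rho=\sum_{j\in\N^r}q^j\,1_j\in\A^{\otimes r}[[q]].
\]
We regard $\C[q^{-1}]$ as the $\C[q]$-module in which monomials with a positive exponent vanish.

\begin{lem}\label{lem:sew}
The map $m\otimes q^{-j}\mapsto m\otimes1_j$ induces a quasi-isomorphism
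\[
C(X;M)\otimes_{\C[q]}\C[q^{-1}]\simeq C(\wt X;M\otimes\A^{\otimes r}),
\]
under which $q_a$ corresponds to $\q_a$. Consequently $m\mapsto m\otimes\rho$ defines a chain map $\sigma:C(X;M)\to C(\wt X;M\otimes\A^{\otimes r})[[q]]$.
\end{lem}

\begin{proof}
Take $M$ termwise projective and fix a simplicial degree. Work over $\OO(B_0)[q]/(q_1^N,\dots,q_r^N)$. Let $\mathfrak n$ be the Lie algebra of local sections at the $r$ nodes. It lies in the completed mode algebras at the points $y_a^\pm$. Gluing shows that $\g_X=\g_{\wt X}\cap\mathfrak n$. Since $X\setminus\x$ is affine, $\g_{\wt X}+\mathfrak n$ is the whole sum of the completed mode algebras, modulo the centre.

The module induced from the trivial $\mathfrak n$-module is $(\ker\q^N)^{\otimes r}$, by \eqref{eq:node}. As a $\g_{\wt X}$-module it is therefore induced from $\g_X$. Shapiro's lemma identifies the Lie algebra homology of the two sides, and Lemma~\ref{lem:acyc} shows that it lies in degree zero. Now take the union over $N$. The coefficient of $q^j$ in $\sigma(c)$ is the image of $c\otimes q^{-j}$.
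\end{proof}

We recall the connection on coinvariants \cite{TUY,FB,DGT,GZ}. Let $\xi$ be a vector field on $B$ tangent to the discriminant. It acts by $\xi$ plus the Virasoro operators given by the expansions at $\x$ of a lift of $\xi$ to $X\setminus\x$. This defines a projectively flat logarithmic connection $\nabla$, natural in $R$ and $M$. Its ambiguity and curvature are scalar forms which do not depend on $M$. After adding a holomorphic scalar form, we have in a plumbing family
\begin{equation}\label{eq:hor}
\sigma\circ\nabla=\Bigl(\wt\nabla+\sum_a\Theta_a\frac{dq_a}{q_a}\Bigr)\circ\sigma .
\end{equation}

This is the usual horizontality of sewing, and its proof uses only the relations \eqref{eq:node} for $v=T$. Indeed, near the $a$-th node the lift has the vertical part $\alpha x\partial_x+\beta y\partial_y$ with $\alpha+\beta=\xi(q_a)/q_a$. Expand it in $q$ and use it as the lift on $\wt X$. The additional Virasoro operators at $y_a^\pm$ act on $\rho$ as $(\alpha+\beta)L_0$, and $L_0\rho=(q_a\partial_{q_a}+\Theta_a)\rho$.

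\begin{prop}\label{prop:sew}
Let $\wt X$ be smooth and $M\in\D_k$. Compose $\sigma$ with $\A\to\U$. The resulting map on homology converges, and where all $q_a\neq0$ it is an isomorphism
\[
H_iC(X;M)\simeq H_iC(\wt X;M\otimes\U^{\otimes r})\otimes_{\OO(B_0)}\OO(B).
\]
\end{prop}

\begin{proof}
By Theorem~\ref{thm:finite} and \eqref{eq:hor}, the images of a finite set of generators solve a system with simple poles along the divisors $q_a=0$. Hence they converge \cite{De}. The formula for $\rho$ shows that $\sigma$ is the composite of the maps for the individual nodes. So we may assume that $r=1$ and that $B_0$ is a point.

Let $C$ be the base change of $C(X;M)$ to $\C[[q]]$. Put $K=\C((q))$ and write $\nabla$ for $\nabla_{q\partial_q}$. By Lemma~\ref{lem:sew} and \eqref{eq:hor}, taking the constant term of $\sigma$ gives
\[
(C\otimes K)/qC\simeq C(\wt X;M\otimes\A),
\]
with $\nabla$ corresponding to $\Theta$. Here $C/qC$ corresponds to $\ker\q=\M\otimes_A\M^t$, on which $\Theta$ acts through $L_0\in A$. By the K\"unneth spectral sequence, the eigenvalues of $\nabla$ on $H_*(C/qC)$ lie in $\Sp$.

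Let $\lambda\in\Lambda$, so that $\lambda\notin\Sp+\Z_{\geq1}$. Then $\nabla-\lambda$ is bijective on $H_*(q^nC/q^{n+1}C)$ for all $n\geq1$. By finite generation it is bijective on each $H_i(qC)$. It is then also bijective on the finite dimensional $q$-torsion of $H_i(qC)$, and on the quotient by this torsion. The long exact sequence now identifies the generalized $\lambda$-eigenspaces of $H_i(C\otimes K)$ and $H_iC(\wt X;M\otimes\A)$.

The sum over $\lambda\in\Lambda$ of the latter eigenspaces is $H_iC(\wt X;M\otimes\U)$. The sum of the former is a $\C$-form of $H_i(C\otimes K)$, since this is a regular singular connection with exponents in $\Lambda+\Z$. On this form $\sigma$ equals its constant term, again by \eqref{eq:hor}. So $\sigma\otimes K$ is an isomorphism.
\end{proof}

\subsection{The factorization theorem}

A \emph{marked surface} $\Sigma$ is a closed oriented surface with $k$ marked points and tangent vectors at them. We require that each component has a marked point, and that each spherical component has two. A multicurve $\Gamma\subset\Sigma$ is \emph{admissible} if every component of its complement contains a marked point. Let $\Sigma_\Gamma$ be obtained by cutting along $\Gamma$ and closing each new boundary circle by a marked disc.

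By Theorem~\ref{thm:finite} and the connection, the groups $H_iC(X;M)$ form a projectively flat vector bundle on the Teichm\"uller space of $\Sigma$. This space is contractible. Trivializing the scalar curvature, we obtain a space $Z_i(\Sigma;M)$ of flat sections. The $Z_i(\Sigma;-)$ form a homological functor on $\D_k$, and diffeomorphisms act on it projectively.

\begin{thm}\label{thm:fact}
For every admissible multicurve $\Gamma$ with $r$ components, there is an isomorphism of homological functors
\[
s_\Gamma:Z_*(\Sigma;M)\simeq Z_*(\Sigma_\Gamma;M\otimes\U^{\otimes r}).
\]
These isomorphisms commute with diffeomorphisms and with the insertion of $V$, and they satisfy $s_{\Gamma\cup\Gamma'}=s_{\Gamma'}\circ s_\Gamma$. The Dehn twist about a component of $\Gamma$ acts by $e^{2\pi iL_0}$ on one leg of the corresponding $\U$. All these identities hold up to non-zero scalars independent of $M$.
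\end{thm}

\begin{proof}
Put $s_\Gamma=\prod_aq_a^{\Theta_a}\circ\sigma$. By Proposition~\ref{prop:sew} and \eqref{eq:hor}, this identifies the spaces of flat sections. The choices involved are a point of the Teichm\"uller space of $\Sigma_\Gamma$, local coordinates, and values of $\log q_a$ with $q_a$ small. They form a contractible space, and \eqref{eq:hor} holds in all directions on it. So $s_\Gamma$ is independent of these choices, and hence commutes with diffeomorphisms.

The other compatibilities already hold for the power series $\sigma$. The Dehn twist adds $2\pi i$ to $\log q_a$, and $e^{2\pi i\Theta}=e^{2\pi iL_0}$.
\end{proof}

\begin{corollary}
For every elliptic curve $X$, $H^\ch_*(X,V)\simeq HH_*(\U)$.
\end{corollary}

\begin{proof}
Cut along a non-separating curve and apply Lemma~\ref{lem:two}.
\end{proof}

\section{Projective covers of the modules $\X^\pm_{r,s}$}\label{sec:acyc}

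\subsection{Derived fusion with a rigid module}

Write $Z(O|M_1,\dots,M_r)$ for $Z$ of a sphere with $O$ at infinity and $M_1,\dots,M_r$ on the real line. For a projective $P$, Lemma~\ref{lem:two} gives
\begin{equation}\label{eq:test}
Z_i(\wt P|Y)=Z_0(P|H_iY)=\Hom(P,(H_iY)^*)^*.
\end{equation}

Let $\F(M,N)\in\D_1$ be the complex of a three-pointed sphere with $M$, $N$ and one leg of $\U$ inserted. By Theorem~\ref{thm:fact}, a disc containing $M$ and $N$ can be replaced by one point carrying $\F(M,N)$. For $M,N\in\CC$, the dual of $Z_0(O|M,N)$ is a space of intertwining operators, so $H_0\F(M,N)=M\boxtimes N$. In degree zero, sewing is the composition of intertwining operators. Hence the maps of Theorem~\ref{thm:fact} give there the associativity, the braiding $c$ and the twist $\theta$ of \cite{HLZ}.

\begin{lem}\label{lem:uniq}
Let $N\in\CC$. A morphism from a homological functor on $\D_1$ to $Z_*(-|N)$ vanishes if it vanishes in degree zero.
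\end{lem}

\begin{proof}
Given $O$, choose a triangle $O_1\to\wt P\to O$ with $O_1\in\D_1$. By \eqref{eq:test}, $Z_i(O|N)\to Z_{i-1}(O_1|N)$ is injective for $i>0$. Use induction on $i$.
\end{proof}

\begin{prop}\label{prop:flat}
If $M\in\CC$ is rigid, then $H_i\F(M,Y)=M\boxtimes H_iY$ for all $Y\in\D_1$.
\end{prop}

\begin{proof}
It suffices to show that $Y=\tau_{\geq1}\F(M,N)$ vanishes for $N\in\CC$. Let $M^\vee$ be the dual of $M$. Let $Q$ be the homotopy fibre product of the coevaluation $V\to M\boxtimes M^\vee$ and the map $\F(M,M^\vee)\to M\boxtimes M^\vee$. Then $H_0Q=V$. The maps $Q\to\F(M,M^\vee)$, $\F(M^\vee,M)\to V$ and $Q\to V$ induce, respectively,
\begin{gather*}
Z(O|Q,M,N)\xrightarrow{\ \alpha\ }Z(O|M,M^\vee,M,N)\xrightarrow{\ \beta\ }Z(O|M,N),\\
\pi:Z(O|Q,M,N)\longrightarrow Z(O|M,N).
\end{gather*}
Each of these maps is supported in a disc, and commutes with cutting along curves disjoint from that disc.

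First cut along a curve around $M,M^\vee,M$. The outer piece is an object $O'\in\D_1$, and $\beta\alpha$ and $\pi$ become morphisms $Z(O'|Q,M)\to Z(O'|M)$ which are natural in $O'$. They agree in degree zero by the duality axiom. By Lemma~\ref{lem:uniq}, $\beta\alpha=\pi$ up to a non-zero scalar.

Next cut along a curve around $M^\vee,M,N$. The composite
\[
Z(O'|M^\vee,Y)\to Z(O'|M^\vee,M,N)\to Z(O'|N)
\]
is zero by Lemma~\ref{lem:uniq}, because its source vanishes in degree zero. So $\beta$ kills the image of $Z(O|M,M^\vee,Y)$. The map $\alpha$ sends the image of $Z(O|Q,Y)$ into that image. Hence $\pi$ kills the image of $Z(O|Q,Y)$.

Suppose that $m$ is least with $H_mY\neq0$. For $O=\wt P$, the composite $Z_m(O|Q,Y)\to Z_m(O|M,N)$ is the identity of $Z_0(P|H_mY)$. This space is non-zero for some $P$, which is a contradiction.
\end{proof}

\subsection{The category of $\W$-modules modulo minimal modules}

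From now on $V=\W$. Let $\Smin\subset\CC$ be the subcategory of modules with only minimal composition factors. Let $\I$ be the class of finite direct sums of projective covers of the $\X^\pm_{r,s}$. We use the following known facts, in which $r^\vee=p_+-r$ and $s^\vee=p_--s$.

\begin{prop}[\cite{TW,Na1,Na2}]\label{prop:known}
\begin{enumerate}
\item All simple modules are self-contragredient. The algebra $\W$ is a non-split extension of $L(0)=L(h_{1,1})$ by the ideal $\X^+_{1,1}$. The category $\Smin$ is semisimple, and consists of the modules killed by this ideal.
\item The socle of each indecomposable projective module is isomorphic to its top. The module $\PP(h_{r,s})$ has $L(h_{r,s})$ as a composition factor three times, and each of $\X^+_{r,s}$, $\X^+_{r^\vee,s^\vee}$, $\X^-_{r^\vee,s}$, $\X^-_{r,s^\vee}$ twice. It has no other composition factors.
\item The following modules are summands of tensor products of the rigid self-dual modules $\K_{1,2}$ and $\K_{2,1}$, and so are rigid:
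\begin{itemize}
\item the objects of $\I$, and the simple modules $\X^+_{p_+,s}$ and $\X^+_{r,p_-}$;
\item the self-dual extensions $\K_{r,s}$ of $L(h_{r,s})$ by $\X^+_{r,s}$;
\item the modules $\mathcal Q(\X^+_{a,b})_{c,d}$, whose socle layers are $\X^+_{a,b}$, $2\X^-_{c,d}$, $\X^+_{a,b}$ up to a minimal summand. Every non-projective $\X^-_{c,d}$ occurs in this way.
\end{itemize}
\end{enumerate}
\end{prop}

By (1) and the Jacobi identity, $\Smin$ is a tensor ideal. By (1) and (2), the objects of $\I$ are self-contragredient, and hence injective.

\begin{lem}\label{lem:ideal}
For $P\in\I$ and $M\in\CC$ we have $P\boxtimes M\in\I$. If $M\in\Smin$, then $P\boxtimes M=0$. If $P\boxtimes M=0$ for all $P\in\I$, then $M\in\Smin$.
\end{lem}

\begin{proof}
For $L,L'\in\Smin$ we have $\Hom(P\boxtimes L,L')=\Hom(P,(L\boxtimes L'^*)^*)=0$. Since $P\boxtimes L\in\Smin$, it follows that $P\boxtimes L=0$. If $M$ is rigid, then $P\boxtimes M$ is projective and $\Hom(P\boxtimes M,L)=\Hom(P,L\boxtimes M^\vee)=0$. So $P\boxtimes M\in\I$.

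Consider the class of all $M$ with $P\boxtimes M\in\I$. It is closed under summands. The functor $P\boxtimes-$ is exact, and the objects of $\I$ are projective and injective. So if the class contains two terms of a short exact sequence, it contains the third. By Proposition~\ref{prop:known}(3), it contains the $\X^+_{r,s}$, then the $\X^-_{r,s}$, and then all modules.

For the last claim, let $P$ cover $\X^+_{1,1}$ and use the exact sequence $P\boxtimes M\to M\to L(0)\boxtimes M\to0$.
\end{proof}

\begin{lem}\label{lem:kun}
Let $P\in\I$ and $r\geq1$. The functor $Z_0(P|-,\dots,-)$ is exact, and it vanishes if one argument lies in $\Smin$. For $Y\in\D_r$, the map $\tau_{\geq i}Y\to Y$ induces an isomorphism
\[
Z_0(P|H_iY)\simeq Z_i(\wt P|Y).
\]
\end{lem}

\begin{proof}
Let $M,N\in\CC$. By Lemma~\ref{lem:ideal}, both $P$ and $P\boxtimes M$ are rigid. So Proposition~\ref{prop:flat} and factorization give, for $i>0$,
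\[
P\boxtimes H_i\F(M,N)\simeq H_i\F(P,\F(M,N))\simeq H_i\F(P\boxtimes M,N)=0.
\]
Hence $H_i\F(M,N)\in\Smin$ for $i>0$. If $M\in\Smin$, this also holds for $i=0$.

By \eqref{eq:test} and induction on $r$, the space $Z_*(\wt P|M_1,\dots,M_r)$ lies in degree zero for all $M_j\in\CC$, and it vanishes if some $M_j\in\Smin$. The Postnikov filtration of $Y$ gives the rest.
\end{proof}

Thus the Serre quotient $\ov\CC=\CC/\Smin$ is a braided category with an exact tensor product. Its projective objects are the images of $\I$, and the functors $Z_0(P|-)$, $P\in\I$, are jointly faithful on it. Write $\ov H_iY$ for the image of $H_iY$ in $\ov\CC$. Lemma~\ref{lem:kun} gives the K\"unneth formula
\begin{equation}\label{eq:kun}
\ov H_*\F(X,Y)=\ov H_*X\boxtimes\ov H_*Y\qquad(X,Y\in\D_1).
\end{equation}

\subsection{The first higher homology}

We want to show that $\ov H_i\wt P=0$ for all $P\in\I$ and $i>0$. Assume the contrary, and let $n>0$ be the least degree in which this fails.

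Let $\Phi$ be the right exact endofunctor of $\ov\CC$ with $\Phi P=\ov H_n\wt P$ for $P\in\I$. A map $P\to H_0Y$ lifts uniquely to a map $\wt P\to Y$. This gives a natural map
\[
\kappa_Y:\Phi\ov H_0Y\to\ov H_nY.
\]
For the bimodule $\U$ we have $\ov H_i\U=0$ for $0<i<n$, and $\ov H_n\U=\Phi\ov H_0\U$, where $\Phi$ is applied to the first leg.

\begin{lem}\label{lem:E}
There are an object $E\in\ov\CC$ and an isomorphism $\Phi\simeq E\boxtimes-$ such that $\theta_{E\boxtimes M}=1\boxtimes\theta_M$ for all $M\in\ov\CC$, and
\begin{equation}\label{eq:leib}
\kappa_{\F(X,Y)}=\kappa_X\boxtimes1+(1\boxtimes\kappa_Y)\circ(c_{E,\ov H_0X}\boxtimes1).
\end{equation}
\end{lem}

\begin{proof}
Let $P_1,P_2\in\I$. By \eqref{eq:kun}, the map $\kappa$ for $\F(\wt P_1,\wt P_2)$ has two components
\[
\phi:\Phi(P_1\boxtimes P_2)\to\Phi P_1\boxtimes P_2,\qquad \phi':\Phi(P_1\boxtimes P_2)\to P_1\boxtimes\Phi P_2 .
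\]
They extend to all of $\ov\CC$ by right exactness. By naturality, $\kappa_{\F(X,Y)}=(\kappa_X\boxtimes1)\phi+(1\boxtimes\kappa_Y)\phi'$.

Let $P_0\in\I$, and suppose that $H_0Y\in\I$. Then $Z_0(P_0|\kappa_Y)$ is the map $Z_n(\tau_{\geq n}\wt P_0|Y)\to Z_n(\wt P_0|Y)$. Indeed, both maps are natural in $Y$, and they agree for $Y=\wt P$. Now apply Lemma~\ref{lem:kun} to $Z_n(\wt P_0|\wt P_1,\wt P_2)$, with $\wt P_1$ as the distinguished insertion. It shows that this space is the direct sum of the contributions of $H_n\wt P_0$ and $H_n\wt P_2$. In other words, $\kappa$ is injective with image complementary to $P_1\boxtimes\Phi P_2$. So $\phi$ is an isomorphism.

The isomorphisms of Theorem~\ref{thm:fact} are natural in all insertions. So they commute with $\kappa$ and with the K\"unneth maps. Compute $\kappa$ for a triple product in the two possible ways, and compare the components in $\Phi P_1\boxtimes P_2\boxtimes P_3$. Suppressing associators, we obtain
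\[
\phi_{M_1,M_2\boxtimes M_3}=(\phi_{M_1,M_2}\boxtimes1)\circ\phi_{M_1\boxtimes M_2,M_3}.
\]
Put $E=\Phi\W$, and identify $\Phi M$ with $E\boxtimes M$ by $\phi_{\W,M}$. The case $M_1=\W$ shows that $\phi$ becomes the identity. The half twist exchanging two points gives
\[
\phi'_{M_1,M_2}=c_{E\boxtimes M_2,M_1}\circ(1\boxtimes c_{M_2,M_1})^{-1}=c_{E,M_1}\boxtimes1 .
\]
This proves \eqref{eq:leib}.

Finally, the left and right actions of $L_0$ on $\U_{ij}$ differ by an integer. Hence $\theta_{\Phi M}=\Phi(\theta_M)$.
\end{proof}

\subsection{The twice marked torus}

\begin{prop}\label{prop:torus}
We have $\ov H_i\wt P=0$ for all $P\in\I$ and $i>0$.
\end{prop}

\begin{proof}
We keep the assumption of the previous subsection. Let $\Sigma=\mathbb R^2/\Z^2$, with marked points $x=(0,0)$ and $y=(\frac12,\frac12)$. For $P_1,P_2\in\I$ put
\[
\mathbb H=Z_n(\Sigma;\wt P_1,\wt P_2),\qquad\mathbb D=Z_0(\Sigma;P_1,P_2,E),
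\]
where $E$ is inserted at a third point $z$. By factorization and Lemma~\ref{lem:kun}, $\mathbb D$ depends only on the class of $E$ in $\ov\CC$. We regard $\mathbb H$ as having $\W$ inserted at $z$, so that the scalar ambiguities of Theorem~\ref{thm:fact} are the same for both spaces.

\emph{Step 1: $\mathbb D$ is canonically independent of $z$.} The monodromy in $z$ and its tangent vector is generated by the rotation and by the pushes along three simple loops. These are the two generating circles of the torus and a small loop around $y$. The rotation acts by $\theta_E=1$.

Up to rotations, a push is the quotient of the Dehn twists about two parallel curves bounding an annulus containing $z$. After cutting along these curves, it acts by $\theta_{E\boxtimes M}\circ(1\boxtimes\theta_M)^{-1}$ for a suitable $M$. This is the identity by Lemma~\ref{lem:E}. So the push acts by a scalar which does not depend on the insertions. Replacing $E$ by $\W$ shows that the scalar is one.

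\emph{Step 2: the maps $\iota$.} Let $\gamma$ be a co-oriented non-separating curve. Cut along it, and move $z$ next to the first leg of $\U$. The map $\tau_{\geq n}\U\to\U$ gives
\[
\iota_\gamma:\mathbb D\simeq Z_0(\Sigma_\gamma;P_1,P_2,\ov H_n\U)\longrightarrow\mathbb H .
\]
Similarly $\tau_{\geq n}\wt P_2\to\wt P_2$ gives $\iota_y:\mathbb D\to\mathbb H$. For a mapping class $f$ we have $f\iota_\gamma f^{-1}=\iota_{f\gamma}$ and $f\iota_yf^{-1}=\iota_y$, with no scalar ambiguity.

Let $b$ be the horizontal circle at height $\frac14$. Lemma~\ref{lem:kun} applies to the sphere $\Sigma_b$. Together with the minimality of $n$, it gives an isomorphism
\begin{equation}\label{eq:sum}
(\iota_b,\iota_y):\mathbb D\oplus\mathbb D\simeq\mathbb H .
\end{equation}

Let $a_\pm$ be the vertical circles with first coordinate $\frac12\pm\frac14$, both co-oriented to the right. Cut along both. The piece containing $y$ fuses the leg of $\U$ at $a_-$ with $\wt P_2$. The maps $\iota_{a_+}$, $\iota_{a_-}$ and $\iota_y$ are induced by $\kappa_{\F(\U,\wt P_2)}$, $\kappa_\U\boxtimes1$ and $1\boxtimes\kappa_{\wt P_2}$. The braiding in \eqref{eq:leib} only moves $z$, and so is trivial on $\mathbb D$ by Step 1. Hence
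\begin{equation}\label{eq:pants}
\iota_{a_+}=\iota_{a_-}+\iota_y .
\end{equation}

\emph{Step 3: a trace.} Let $f$ push $y$ once to the left around the horizontal circle through $y$. It fixes $b$ and carries $a_+$ to $a_-$. By \eqref{eq:sum} there is a unique map $\pi:\mathbb H\to\mathbb D$ with $\pi\iota_b=0$ and $\pi\iota_y=1$, and it commutes with $f$. So $\pi\iota_{a_+}$ and $\pi\iota_{a_-}$ are conjugate endomorphisms of $\mathbb D$. Composing \eqref{eq:pants} with $\pi$ and taking traces gives $\dim\mathbb D=0$.

On the other hand, $H_0\U$ maps onto $\X^+_{1,1}\otimes\X^+_{1,1}$, and $\X^+_{1,1}$ is the unit of $\ov\CC$. So $\mathbb D$ maps onto $Z_0(P_1|\Phi P_2)$. By the choice of $n$, this is non-zero for some $P_1$ and $P_2$, which is a contradiction.
\end{proof}

\begin{thm}\label{thm:acyclic}
Let $P$ be the projective cover of some $\X^\pm_{r,s}$. For every connected smooth projective curve $X$ and all $M_2,\dots,M_k\in\CC$,
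\[
H^\ch_i(X,\W;P,M_2,\dots,M_k)=0\qquad(i>0).
\]
Moreover $\wt P\simeq P$. For $i>0$, the bimodule $H_i\U$ is a direct sum of outer tensor products of minimal modules.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:torus}, $\ov H_i\U=0$ for $i>0$. Cut $X$ along non-separating curves down to a sphere. Lemma~\ref{lem:kun} shows that $Z_i(X;\wt P,M_2,\dots,M_k)=0$ for $i>0$.

Put $P_1=P\boxtimes P^\vee\in\I$. The higher homology of $\wt P$ lies in $\Smin$. So $\F(P_1,\wt P)\simeq P_1\boxtimes P$ by Proposition~\ref{prop:flat} and Lemma~\ref{lem:ideal}. Therefore
\[
Z_i(X;P_1\boxtimes P,M_2,\dots,M_k)\simeq Z_i(X;\wt P,P_1,M_2,\dots,M_k)=0\qquad(i>0).
\]
By the duality axiom, $P$ is a summand of $P_1\boxtimes P$. This proves the vanishing.

Suppose that $m>0$ is least with $H_m\wt P\neq0$. The triangle $\tau_{\geq1}\wt P\to\wt P\to P$ gives
\begin{equation}\label{eq:detect}
Z_{m+1}(P|M)\simeq\Hom(H_m\wt P,M^*)^*\qquad(M\in\CC),
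\end{equation}
which contradicts the vanishing. So $\wt P\simeq P$. By \eqref{eq:test}, each leg of $H_i\U$, $i>0$, then has only minimal composition factors.
\end{proof}

In particular, suppose that $M_1$ has a projective resolution by objects of $\I$. This holds in every block without a minimal module. Then the resolution computes $H^\ch_*(X,\W;M_1,\dots,M_k)$ in every genus.

\section{Projective covers of the minimal modules}\label{sec:min}

\subsection{Derivations and the second chiral homology}

Let $I\in\CC$ have integral weights, and put $\Y(m,z)a=e^{zL_{-1}}Y(a,-z)m$ for $m\in I$ and $a\in V$. A \emph{derivation} is a weight preserving map $\delta:V\to I$ with $\delta T=0$ and
\[
\delta\,Y(a,z)b=Y(a,z)\delta b+\Y(\delta a,z)b .
\]
It is \emph{inner} if $\delta=\Res_z\Y(\varphi,z)$ for some $\varphi\in I[1]$.

\begin{prop}\label{prop:der}
There is a linear map from the space of derivations $V\to I$ to $H^\ch_2(\mathbb P^1,V;V,I^*)^*$ whose kernel consists of inner derivations.
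\end{prop}

\begin{proof}
Put $V$ at $0$ and $I^*$ at $\infty$. Let $C$ be the chiral chain complex, computed on $\C^\times$ (cf.\ \cite{EH2}). Its $1$-chains are one-forms with values in $V$, tensored with $V\otimes I^*$. Its $2$-chains are given by functions in one variable with values in $V$, and by two-forms in two variables with values in $V\otimes V$.

The map $\delta$ is a derivation of the square-zero extension $V\oplus I$, with $\delta^2=0$. Twist the chiral algebra of $V\oplus I$ on $\C^\times$ by the gauge transformation $z^\delta$. This changes the connection by $\delta/z$, and replaces the product by $Y((z/w)^{\delta}a,z-w)b$. The result is a chiral algebra which acts on $V\otimes I^*$ through its quotient $V$. Divide its chain complex by the chains with at least two factors from $I$. We obtain an exact sequence
\[
0\to C'\to\wt C\to C\to0,
\]
where $C'$ consists of the chains with exactly one such factor.

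Since $\Y$ is an intertwining operator, its matrix elements define a $1$-cocycle on $C'$. Its image under the connecting map lies in $H_2(C)^*$ and depends linearly on $\delta$. This is the required map.

Suppose that the image vanishes. Then the cocycle extends to $\wt C$, and we may take the extension homogeneous. It gives operators $\psi(a,z):V\to I((z))$ for $a\in V$. Put $\psi_0=\Res_z\psi(T,z)$. The boundaries of the chains $a\,z^j$ and $(T\otimes a)\,w^jdz\,dw$ give, respectively,
\begin{align*}
\psi(L_{-1}a,w)&=\partial_w\psi(a,w)+w^{-1}\Y(\delta a,w),\\
\psi(L_{-1}a,w)&=[L_{-1},\psi(a,w)]+\psi_0Y(a,w)-Y(a,w)\psi_0 .
\end{align*}
In the second line we used $\delta T=0$. Apply both right-hand sides to the vacuum, and put $g(w)=\psi(a,w)|0\rangle$ and $\varphi=\psi_0|0\rangle\in I[1]$. We get
\[
(\partial_w-L_{-1})g+w^{-1}e^{wL_{-1}}\delta a=\psi_0e^{wL_{-1}}a-Y(a,w)\varphi .
\]
Multiply by $e^{-wL_{-1}}$ and take the residue. The first term is a total derivative and the third is regular. So $\delta a=\Res_w\Y(\varphi,w)a$.
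\end{proof}

\subsection{Derivations of $\W$ with values in $\W^*$}

McRae and Sopin \cite{MS} proved that $PSL_2(\C)$ acts on $\W$ by automorphisms, and that the fixed points form the Virasoro subalgebra $V_c$. We have $\W=V_c+\X^+_{1,1}$. Following their construction, consider the module map $\nu:\W^*\to\W$ with image $\X^+_{1,1}$ and kernel $L(0)$.

The map $\nu$ is unique up to a scalar, and hence equivariant. The group acts trivially on its kernel and cokernel. So $\nu$ is bijective on the non-trivial isotypic components. For $\xi\in\mathfrak{sl}_2$ we can therefore define $\delta_\xi:\W\to\W^*$ to be $\nu^{-1}\xi$ on these components and zero on $V_c$. Then
\[
\nu\delta_\xi=\xi\ \text{ on }\W,\qquad\delta_\xi\nu=\xi\ \text{ on }\W^* ,
\]
and $\delta_\xi$ commutes with the Virasoro algebra.

\begin{lem}\label{lem:lift}
The map $\delta_\xi$ is a derivation.
\end{lem}

\begin{proof}
For $a',b'\in\W^*$, the difference $Y(\nu a',z)b'-\Y(a',z)\nu b'$ is an intertwining operator with values in $\ker\nu=L(0)$. The module $\W^*$ is a quotient of an object $P\in\I$. So $\W^*\boxtimes\W^*$ is a quotient of $P\boxtimes P\in\I$, and has no minimal quotient. Hence the difference vanishes.

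For $a\in\W$ and $b=\nu b'$ we then have
\begin{align*}
\delta_\xi Y(a,z)b=\xi\,Y(a,z)b'&=Y(a,z)\xi b'+Y(\nu\delta_\xi a,z)b'\\
&=Y(a,z)\delta_\xi b+\Y(\delta_\xi a,z)b .
\end{align*}
This proves the identity when $b\in\X^+_{1,1}$, and by skew-symmetry when $a\in\X^+_{1,1}$. For $a,b\in V_c$ all its terms vanish.
\end{proof}

The socle of $\W^*$ is $L(0)$, so its injective hull is $I=\PP(h_{1,1})^*$.

\begin{lem}\label{lem:outer}
For $\xi\neq0$, the derivation $\delta_\xi:\W\to I$ is not inner.
\end{lem}

\begin{proof}
We have $L(0)[1]=0$. By \cite{TW}, the lowest weights of the other composition factors
\[
\X^+_{1,1},\quad\X^+_{p_+-1,p_--1},\quad\X^-_{p_+-1,1},\quad\X^-_{1,p_--1}
\]
of $I$ are $(p_+-1)(p_--1)$, $1$, $p_+p_-+p_--p_+$ and $p_+p_--p_-+p_+$. Only the second is at most one, and its lowest weight space is one dimensional. So $\dim I[1]=2$ by Proposition~\ref{prop:known}(2).

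The map $\xi\mapsto\delta_\xi$ is injective. Hence the $\xi$ for which $\delta_\xi$ is inner form a subspace of dimension at most two. The action of each element of $PSL_2(\C)$ on $\W^*$ extends to the injective hull, so this subspace is $PSL_2(\C)$-stable. It is therefore zero.
\end{proof}

\begin{thm}\label{thm:minimal}
For all $1\leq r<p_+$ and $1\leq s<p_-$,
\[
\dim H^\ch_2\bigl(\mathbb P^1,\W;\PP(h_{r,s}),L(h_{r,s})\bigr)\geq3 .
\]
The first homology of the derived projective cover of $\PP(h_{r,s})$ contains $3L(h_{r,s})$. Consequently, an indecomposable projective $\W$-module $P$ satisfies $\wt P\simeq P$ if and only if its top is not a minimal module.
\end{thm}

\begin{proof}
Put $P=\PP(h_{1,1})$. By Proposition~\ref{prop:der} and Lemmas~\ref{lem:lift} and~\ref{lem:outer}, $\dim Z_2(P|\W)\geq3$. The isomorphism \eqref{eq:detect} holds for $m=1$ and any projective module. So $\dim\Hom(H_1\wt P,\W^*)\geq3$. By Theorem~\ref{thm:acyclic}, $H_1\wt P\in\Smin$, and so it contains $3L(0)$. Hence $\dim Z_2(P|L(0))\geq3$.

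For general $(r,s)$, put $\K=\K_{r,s}$ and $L=L(h_{r,s})$. The module $\X^+_{r,s}$ is a quotient of an object of $\I$. So for a minimal module $L'$, we have $\K\boxtimes L'=L\boxtimes L'$, which is the fusion product of the minimal model. It contains $L(0)$ once if $L'=L$, and does not contain it otherwise. Since $\K$ is rigid and self-dual, it follows that $\K\boxtimes P=\PP(h_{r,s})\oplus P'$ with $P'\in\I$.

By Theorem~\ref{thm:acyclic}, factorization and Proposition~\ref{prop:flat},
\[
Z_2(\PP(h_{r,s})|L)=Z_2(\K\boxtimes P|L)\simeq Z_2(P|\K\boxtimes L).
\]
The last space has $Z_2(P|L(0))$ as a summand, which proves the inequality. The statement on the first homology follows from \eqref{eq:detect}. The last statement follows by combining this with Theorem~\ref{thm:acyclic}.
\end{proof}

On the two-pointed sphere, the derived functors of coinvariants are dual to $\Ext^i(M,N^*)$. They vanish for projective $M$ and $i>0$. Theorem~\ref{thm:minimal} therefore shows that the chiral homology of $\W$ is not the derived functor of coinvariants, and that $\U$ is not quasi-isomorphic to an ordinary algebra.

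\end{document}
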